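\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pee}{\mathbb P}
\newcommand{\re}{\mathcal R}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathbf e}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{\bf The stationary density as a stabilization threshold in the abelian sandpile model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

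\begin{quote}\footnotesize
{\bf Abstract:} Let $\mu$ be the infinite volume stationary measure of the abelian sandpile on $\Zd$, $d\ge2$, and let $\rho_c$ be its density. We add to $\mu$ an independent stationary ergodic field with values of either sign, and prove that the result is stabilizable if the field has negative mean, and not stabilizable if it has positive mean. For product measures we prove that the same transition takes place in a window around $\rho_c$ which shrinks to a point as the largest atom tends to zero. For shifted Poisson heights the window is exponentially small, which gives the conjecture of Poghosyan, Poghosyan, Priezzhev and Ruelle in infinite volume. We also show that the stabilized product measures converge to $\mu$, and that $\mu$ is the only measure of maximal entropy on recurrent configurations.
\end{quote}

\section{Introduction}

The abelian sandpile \cite{BTW,Dhar} reaches a critical state without any visible tuning. Dickman, Mu\~noz, Vespignani and Zapperi \cite{DMVZ} proposed that this state is the critical point of a conservative system whose parameter is the density of sand. In the formulation of Meester and Quant \cite{MQ} and of Fey-den Boer and Redig \cite{FR}, one starts from a random configuration on $\Zd$ and asks whether it can be stabilized with finitely many topplings per site. The prediction is that the answer changes at the density $\rho_c$ of the stationary measure $\mu$.

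In this generality the prediction is wrong. Densities below $d$ are stabilizable, densities above $2d-1$ are not, and in between both behaviors occur \cite{MQ,FR,FMR}. There are counterexamples even among product measures \cite{FLP}. The main positive result of \cite{FR} is that $\mu$ is \emph{maximal stabilizable}: an independent non-negative field of positive density cannot be added to it. The proof assumes that the infinite volume addition operators exist and preserve $\mu$. This was verified for $d\ge3$ by J\'arai and Redig \cite{JR}, and the finiteness of avalanches needed for $d=2$ was recently proved by Bou-Rabee \cite{BR}. We therefore regard maximal stabilizability as known in all dimensions. It describes one side of the transition, and only for additions to $\mu$ itself.

For product measures, we know of no earlier result that locates the transition near $\rho_c$. The best general upper bound in the plane is due to Hough, Jerison and Levine \cite{HJL}, who lower the bound $3$ by an amount depending on the spread of the heights. For Poisson heights on $\Z^2$, the simulations of Fey, Levine and Wilson \cite{FLW} put the threshold at $2.125288$, whereas $\rho_c=17/8$ \cite{PPR,KW}. Poghosyan, Poghosyan, Priezzhev and Ruelle \cite{PPPR} conjectured that the discrepancy disappears if the grains are dropped on a background of height $h\to-\infty$. Levine \cite{Lev} proved this on a fixed finite graph, and proposed returning to the infinite volume problem.

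In this paper we show that the prediction is correct for initial states whose toppling invariants are uniformly distributed, and nearly correct if they are nearly uniform. This gives both sides of the transition for perturbations of $\mu$, and it applies to product measures. We use neither addition operators nor the finiteness of avalanches. The case of a perturbation with mean exactly zero is left open.

Section 2 contains the definitions and section 3 the results. In section 4 we prove a large deviation bound for uniform recurrent configurations. Section 5 reduces stabilizability to a question about recurrent configurations. In section 6 we treat perturbations of $\mu$, and in section 7 product measures. An estimate on the Green function is postponed to the appendix.

\section{Basic definitions}

Throughout, $d\ge2$. A height configuration is a map $\sigma:\Zd\to\Z$, and negative heights are allowed. It is \emph{stable} if $\sigma\le 2d-1$ everywhere (heights in \cite{FR} are larger by one). The toppling matrix is
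\[
(\Delta f)(x)=2d f(x)-\sum_{y\sim x}f(y),
\]
and $\Delta_V$ is its restriction to a finite set $V$. We write $\ip fg=\sum_x f(x)g(x)$, $M_V(\sigma)=\sum_{x\in V}\sigma(x)$ and $\tau_y\sigma=\sigma(\cdot+y)$. Further, $\ex(t)=e^{2\pi it}$, $\|t\|$ is the distance from $t$ to $\Z$, and $H$ is Shannon entropy. The cubes $[-n,n]^d\cap\Zd$ are denoted by $V_n$.

Let $m_V(x)$ be the number of topplings at $x$ when $\sigma$ is stabilized in $V$, and let $S_V\sigma=\sigma|_V-\Delta_Vm_V$ be the result. By abelianness, $m_V$ is non-decreasing in $V$ and in $\sigma$. A site that has toppled has non-negative height, so
\begin{equation}\label{dom}
\min(\sigma,0)\le S_V\sigma\le 2d-1 .
\end{equation}

\begin{definition}
The configuration $\sigma$ is stabilizable if $m=\lim_{V\uparrow\Zd}m_V$ is finite everywhere. In that case we put $S\sigma=\sigma-\Delta m$.
\end{definition}

If $m$ is infinite at one site, then it is infinite at all sites, because $\sigma(y)-2d\,m_V(y)+m_V(x)\le2d-1$ for neighbors $x,y\in V$. By a \emph{field} we mean a stationary ergodic random configuration with $\E|\sigma(0)|<\infty$. Its density is $\rho(\sigma)=\E\sigma(0)$. A field is stabilizable with probability one or zero, and in the second case we say that it \emph{explodes}.

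We recall some standard facts, see \cite{Dhar,Jar}. Let $\Gamma$ be a finite connected multigraph with a sink. A configuration $\zeta$ on the other vertices is \emph{recurrent} if $0\le\zeta(x)<\deg(x)$ for all $x$, and every non-empty set $F$ of non-sink vertices contains an $x$ with $\zeta(x)\ge\deg_F(x)$. Here $\deg_F(x)$ counts the edges from $x$ to $F$. The set $\re(\Gamma)$ of recurrent configurations has as many elements as $\Gamma$ has spanning trees.

Let $\Gamma_V$ be obtained from $\Zd$ by identifying $V^c$ to a sink, and put $\re_V=\re(\Gamma_V)$. Each class of the group $K_V=\Z^V/\Delta_V\Z^V$ contains exactly one element of $\re_V$. We write $[\sigma]_V$ for the class of $\sigma|_V$ and $r_V(\sigma)$ for its recurrent element. The characters of $K_V$ are the maps $\sigma\mapsto\ex(\ip\sigma\theta)$ with $\theta$ in
\[
\Theta_V=\{\theta\in(\R/\Z)^V:\Delta_V\theta=0\},\qquad |\Theta_V|=|K_V|=|\re_V|.
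\]

Restrictions of recurrent configurations are recurrent. We denote by $\re$ the compact set of configurations on $\Zd$ all of whose finite restrictions are recurrent. The uniform measures $\mu_V$ on $\re_V$ converge, along any exhaustion of $\Zd$, to a translation invariant measure $\mu$ on $\re$. This measure is tail trivial, hence mixing \cite{AJ,JR,JW}. We put $\rho_c=\mu(\eta(0))$. Note that a sample of $\mu$ or an integrable i.i.d.\ configuration, added to an independent field, is again a field.

\section{The density conjecture and main results}

For $\eps\ge0$, consider the following property of a field $\sigma$:
\begin{equation}\tag{$D_\eps$}
\sigma\text{ is stabilizable if }\rho(\sigma)<\rho_c-\eps,\quad\text{and explodes if }\rho(\sigma)>\rho_c+\eps .
\end{equation}
The density conjecture is $(D_0)$. Our first result is that it holds for every independent perturbation of $\mu$.

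\begin{theorem}\label{t1}
Let $\eta$ have law $\mu$ and let $\alpha$ be an independent field. Then $\eta+\alpha$ is stabilizable if $\rho(\alpha)<0$, and explodes if $\rho(\alpha)>0$.
\end{theorem}

Maximal stabilizability is the special case $\alpha\ge0$. The next two theorems concern product measures. In both, one may take for $\alpha$ a constant.

\begin{theorem}\label{t2}
For every $\eps>0$ there are $a,q>0$ and $M<\infty$, depending only on $d$ and $\eps$, with the following property. Let $\omega$ be an i.i.d.\ field such that
\[
\max_{j\in\Z}\pee(\omega(0)=j)\le q\qquad\text{or}\qquad \E|\omega(0)-\omega(e_1)|^a\ge M .
\]
Then $\omega+\alpha$ satisfies $(D_\eps)$ for every independent field $\alpha$.
\end{theorem}

\begin{theorem}\label{t3}
There are $c,C>0$, depending only on $d$, such that the following holds. If $\omega_\lambda$ is i.i.d.\ Poisson with mean $\lambda\ge1$ and $\alpha$ is an independent field, then $\omega_\lambda+\alpha$ satisfies $(D_\eps)$ with $\eps=Ce^{-c\lambda}$. In particular, the threshold
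\[
\rho_{\rm th}(h)=h+\sup\{\lambda\ge0: h+\omega_\lambda\text{ is stabilizable}\}
\]
satisfies $|\rho_{\rm th}(h)-\rho_c|\le 2Ce^{-c|h|}$ for all sufficiently negative integers $h$.
\end{theorem}

The conservative system also reproduces the whole stationary measure.

\begin{theorem}\label{t4}
Let $\omega^1,\omega^2,\ldots$ be stabilizable i.i.d.\ fields such that $\inf_k\rho(\omega^k)>-\infty$ and $\max_j\pee(\omega^k(0)=j)\to0$. Then the law of $S\omega^k$ converges weakly to $\mu$.
\end{theorem}

For example, this applies to $h+\omega_{\rho-h}$ as $h\to-\infty$, for any fixed $\rho<\rho_c$. The missing mass $\rho_c-\rho$ then sits in holes that become deep and rare. On the way we obtain the following result, which Schmidt and Verbitskiy \cite{SV} proved for the dissipative model and left open for the critical one.

\begin{theorem}\label{t5}
The measure $\mu$ is the unique translation invariant measure of maximal entropy on $\re$.
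\end{theorem}

\begin{remark}
Theorem \ref{t1} does not cover $\rho(\alpha)=0$. We expect explosion for every non-constant i.i.d.\ field $\alpha$ of mean zero, but we have no proof. We also do not determine the best constant $c$ in theorem \ref{t3}.
\end{remark}

\begin{remark}
A large variance is not enough in theorem \ref{t2}. On $\Z^2$, every non-constant i.i.d.\ field with heights $2$ and $4$ explodes \cite{FLP}. Hence so does the i.i.d.\ field equal to $2+k$ with probability $1/(16k)$ and to $2$ otherwise, for $k\ge2$. Its density is $\rho_c-1/16$, and its variance tends to infinity with $k$.
\end{remark}

\section{Large deviations for recurrent configurations}

In this section we show that local statistics under $\mu_V$ deviate from those of $\mu$ with a probability that is exponentially small in the volume. We use two facts about the uniform spanning tree.

\begin{itemize}
\item[a)] The uniform spanning tree of $\Gamma_V$ converges weakly, as $V\uparrow\Zd$, to the wired spanning forest, all of whose trees have one end \cite{Pem,BLPS}. The \emph{past} of the origin is the set of vertices whose path to infinity contains the origin. There are $b,C>0$ such that the past leaves $[-R,R]^d$ with probability at most $CR^{-b}$. See \cite{LMS} for $d\ge3$, and \cite{BM} or \cite[Section 1.2]{BR} for $d=2$.
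\item[b)] Let $T$ be a uniform spanning tree of a finite connected multigraph with $N$ vertices. If $F$ is a function of edge sets which changes by at most one when one edge is changed, then $\pee(|F(T)-\E F(T)|\ge s)\le2e^{-s^2/8N}$ \cite{PP}.
\end{itemize}

We need the burning bijection of Majumdar and Dhar \cite{MD}, in a version where the edges at the sink catch fire at prescribed times. Let $\Gamma$ be a finite connected multigraph with a sink. Fix an order of the edges at each vertex, and an integer $t_e\ge0$ for each edge $e$ at the sink.

Given a spanning tree $T$, the \emph{depth} $D(x)$ of a non-sink vertex $x$ is the length of its path to the sink, plus $t_e$ for the last edge $e$ of this path. An edge $e$ at $x$ has \emph{level} $D(y)$ if it leads to a non-sink vertex $y$, and level $t_e$ otherwise. Let $n_t(x)$ be the number of edges at $x$ of level less than $t$. The first edge of the path from $x$ has level $D(x)-1$. Let $j(x)$ be the number of edges at $x$ of that level which precede it, and put
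\[
\zeta_T(x)=\deg(x)-n_{D(x)}(x)+j(x).
\]

\begin{lemma}\label{burn}
The map $T\mapsto\zeta_T$ is a bijection from the spanning trees of $\Gamma$ onto $\re(\Gamma)$.
\end{lemma}

\begin{proof}
By construction,
\begin{equation}\label{sand}
\deg(x)-n_{D(x)}(x)\le\zeta_T(x)<\deg(x)-n_{D(x)-1}(x).
\end{equation}
In particular $0\le\zeta_T<\deg$. If $x$ has minimal depth in a set $F$, then the left side of (\ref{sand}) is at least $\deg_F(x)$. So $\zeta_T$ is recurrent.

By (\ref{sand}), $D(x)$ is the least $t$ with $\zeta_T(x)\ge\deg(x)-n_t(x)$. The function $n_t$ is determined by the sets $\{D=t'\}$ with $t'<t$. Thus $\zeta_T$ determines $D$ by induction on $t$, and then it determines $j$ and $T$. The map is therefore injective, and the two sets have the same size.
\end{proof}

Let $f$ be a function of the heights in a cube $\Lambda=[-r,r]^d\cap\Zd$, with $0\le f\le1$. For $\zeta\in\re_V$, let $A_Vf(\zeta)$ be the average of $f(\tau_y\zeta)$ over all $y$ with $y+\Lambda\subset V$.

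\begin{proposition}\label{ld}
There are $\kappa=\kappa(d)>0$ and $c_f>0$ such that for every $t\in(0,1]$ and all sufficiently large cubes $V$,
\[
\mu_V\big(|A_Vf-\mu(f)|>t\big)\le\exp(-c_ft^\kappa|V|).
\]
\end{proposition}

The proof conditions on the tree outside the past of $\Lambda$. For a single cube this decomposition goes back to \cite{MD}, see also \cite{AJ,JW,GJ}. Here we apply it to a positive density of cubes at once.

\begin{proof}
Let $T$ be the uniform spanning tree of $\Gamma_V$. Lemma \ref{burn}, with all $t_e=0$, gives a configuration $\zeta=\zeta_T$ with law $\mu_V$.

For a finite set $W\supset\Lambda$, let $\Gamma^*_W$ be the graph formed by the lattice edges inside $W$, together with one edge to a sink for each lattice edge from $\Lambda$ to $W^c$. If it is connected, let $\varphi(W)$ be the mean of $f$ under the uniform measure on $\re(\Gamma_W^*)$.

Fix $R\ge r$ and put $B=[-R,R]^d\cap\Zd$. For $y$ with $y+B\subset V$, let $W_y$ be the set of vertices whose path to the sink meets $y+\Lambda$. Call $y$ \emph{good} if $W_y\subset y+B$, and put $\psi_y=\varphi(W_y-y)$ if $y$ is good and $\psi_y=0$ otherwise. For $\Lambda\subset W\subset B$ we have the following equivalence:
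\begin{equation}\label{local}
W_y=y+W\iff
\begin{array}{l}\text{the edges of $T$ with an endpoint in $y+W$}\\ \text{form a spanning tree of the translate of $\Gamma_W^*$.}\end{array}
\end{equation}
Indeed, both sides say that each component of $T$ in $y+W$ is joined to the rest of $T$ by exactly one edge, and that this edge starts in $y+\Lambda$.

Hence $\psi_y$ and the goodness of $y$ depend only on the edges with an endpoint in $y+B$. By fact a), we can choose $R\le C_ft^{-1/b}$ such that $\pee(y\text{ is not good})\le t$ whenever $\dist(y,V^c)$ is large enough.

Put $L=2R+2$, and let $Y$ be the set of $y$ in a fixed coset of $L\Zd$ with $y+B\subset V$. The cubes $y+B$, $y\in Y$, are disjoint and non-adjacent. So fact b) applies to $\sum_{y\in Y}\psi_y$ and to the number of good $y\in Y$. Each differs from its mean by at most $t|Y|$, except with probability $2\exp(-ct^2|V|/L^{2d})$.

Now condition on the set $I\subset Y$ of good points, on the sets $W_y$ for $y\in I$, and on the edges of $T$ that have no endpoint in $\bigcup_{y\in I}W_y$. These edges form a tree spanning the remaining vertices, so they determine the depths of those vertices. By (\ref{local}), the trees compatible with the conditioning are exactly those obtained by choosing a spanning tree of the translate of $\Gamma^*_{W_y-y}$ for each $y\in I$. These pieces are therefore independent and uniform.

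Each sink edge of such a graph is a lattice edge to some $z\notin W_y$. Give it as $t_e$ the depth of $z$ in $T$, with $t_e=0$ if $z\notin V$. The depths in the piece then agree with those in $T$. All $2d$ edges at a site of $y+\Lambda$ belong to the smaller graph, so on $y+\Lambda$ the two bijections give the same heights. By lemma \ref{burn}, the variables $f(\tau_y\zeta)$, $y\in I$, are conditionally independent with means $\psi_y$.

Hoeffding's inequality now gives
\[
\pee\Big(\Big|\sum_{y\in I}\big(f(\tau_y\zeta)-\psi_y\big)\Big|>t|Y|\Big)\le2e^{-2t^2|Y|}.
\]
We also obtain $|\E f(\tau_y\zeta)-\E\psi_y|\le\pee(y\text{ is not good})$, and $\E f(\tau_y\zeta)\to\mu(f)$ as $\dist(y,V^c)\to\infty$. Combining these estimates, the average of $f(\tau_y\zeta)$ over $Y$ is within $5t+o(1)$ of $\mu(f)$, except with probability $6\exp(-ct^2|V|/L^{2d})$.

The $L^d$ cosets account for all but $o(|V|)$ of the terms of $A_Vf$. A union bound, with $t$ replaced by $t/6$, gives the result with $\kappa=2+2d/b$.
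\end{proof}

\begin{corollary}\label{ent}
Let $\zeta_n$ be random elements of $\re_{V_n}$, and suppose that
\[
\limsup_{n\to\infty}|V_n|^{-1}\big(\log|\re_{V_n}|-H(\zeta_n)\big)\le\delta .
\]
Then $\limsup_n|\E A_{V_n}f(\zeta_n)-\mu(f)|\le C_f\,\delta^{1/(\kappa+1)}$.
\end{corollary}

\begin{proof}
For every event $E\subset\re_{V_n}$, the relative entropy inequality gives
\[
\pee(\zeta_n\in E)\log\frac1{\mu_{V_n}(E)}\le\log|\re_{V_n}|-H(\zeta_n)+\log2 .
\]
By proposition \ref{ld}, the upper limit in question is thus at most $t+\delta/(c_ft^\kappa)$ for every $t\in(0,1]$. Take $t=\min(1,\delta^{1/(\kappa+1)})$, or let $t\downarrow0$ if $\delta=0$.
\end{proof}

\section{From stabilization to recurrence}

The first lemma is well known. We include the proof because heights may be negative.

\begin{lemma}\label{rec}
\begin{itemize}
\item[a)] If $\xi\le2d-1$ on $V$, then $M_V(r_V(\xi))\ge M_V(\xi)$.
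\item[b)] If $m_V>0$ on $F\subset V$, then the restriction of $S_V\sigma$ to $F$ is recurrent.
\end{itemize}
\end{lemma}

\begin{proof}
a) Write $r_V(\xi)=\xi+\Delta_Vg$ with $g$ integer-valued. Suppose that $\min g<0$, and let $F$ be the set where the minimum is attained. On $F$ we have $\Delta_Vg\le\deg_F-2d$, so that $r_V(\xi)<\deg_F$. This contradicts recurrence. Hence $g\ge0$, and so $M_V(\Delta_Vg)\ge0$.

b) In a non-empty subset $F'$ of $F$, take the site whose last toppling comes first. After that toppling its height is non-negative, and it still receives a grain from each of its neighbors in $F'$.
\end{proof}

The next lemma is the half of the conservation of density that we need. The argument is that of \cite{FR,FMR}.

\begin{lemma}\label{cons}
If $\sigma$ is a stabilizable field, then $\E|S_V\sigma(x)-S\sigma(x)|\to0$ as $\dist(x,V^c)\to\infty$, and $\E\, S\sigma(0)\ge\rho(\sigma)$.
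\end{lemma}

\begin{proof}
The first claim follows from stationarity, (\ref{dom}) and dominated convergence. Let $P$ be the transition operator of simple random walk, so that $\Delta=2d(I-P)$. Since $\Delta m=\sigma-S\sigma$ and $P^km\ge0$,
\[
\frac{2d\,m(0)}k\ge\frac1k\sum_{j<k}P^j(\sigma-S\sigma)(0).
\]
The scenery seen from the walk is ergodic \cite[Appendix]{FR}, so the right side converges in $L^1$ to $\rho(\sigma)-\E\, S\sigma(0)$. The left side tends to zero almost surely.
\end{proof}

\begin{proposition}\label{red}
Let $\sigma$ be a field. There are random functions $\beta_n:V_n\to\{0,1,\ldots\}$, with $\beta_n\le(2d-\sigma)^+$ and $\E M_{V_n}(\beta_n)=o(|V_n|)$, such that $\zeta_n=r_{V_n}(\sigma+\beta_n)$ satisfies
\begin{align*}
\liminf_n|V_n|^{-1}\E M_{V_n}(\zeta_n)&\ge\rho(\sigma)\quad\text{if $\sigma$ is stabilizable,}\\
\limsup_n|V_n|^{-1}\E M_{V_n}(\zeta_n)&\le\rho(\sigma)\quad\text{if $\sigma$ explodes.}
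\end{align*}
\end{proposition}

\begin{proof}
If $\sigma$ is stabilizable, take $\beta_n=0$. Then $\zeta_n=r_{V_n}(S_{V_n}\sigma)$, and the claim follows from lemma \ref{rec}a, lemma \ref{cons} and (\ref{dom}).

If $\sigma$ explodes, put $\beta_n(x)=(2d-\sigma(x))^+$ at the sites where $m_{V_n}(x)=0$, and $\beta_n(x)=0$ elsewhere. If $x+V_k\subset V_n$, then monotonicity and stationarity give
\[
\E\beta_n(x)\le\E\big[(2d-\sigma(0))^+;\ m_{V_k}(0)=0\big].
\]
The right side tends to zero as $k\to\infty$, so $\E M_{V_n}(\beta_n)=o(|V_n|)$. Every site topples when $\sigma+\beta_n$ is stabilized in $V_n$. By lemma \ref{rec}b, $\zeta_n=S_{V_n}(\sigma+\beta_n)$. Since stabilization can only lose mass, $M_{V_n}(\zeta_n)\le M_{V_n}(\sigma+\beta_n)$.
\end{proof}

This leads to our first criterion. Define the \emph{entropy deficit} of a field by
\[
\delta(\sigma)=\limsup_{n\to\infty}|V_n|^{-1}\big(\log|K_{V_n}|-H([\sigma]_{V_n})\big).
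\]

\begin{theorem}\label{crit1}
Every field $\sigma$ satisfies $(D_\eps)$ with $\eps=C\,\delta(\sigma)^{1/(\kappa+1)}$, where $C$ depends only on $d$.
\end{theorem}

\begin{proof}
Take $\beta_n$ and $\zeta_n$ from proposition \ref{red}. A non-negative integer variable of mean $s$ has entropy at most $(1+s)\log(1+s)-s\log s$. This function is concave and vanishes at zero, so $H(\beta_n)=o(|V_n|)$. The pair $(\zeta_n,\beta_n)$ determines $[\sigma]_{V_n}$, and hence
\[
H(\zeta_n)\ge H([\sigma]_{V_n})-o(|V_n|).
\]
By corollary \ref{ent} with $f(\zeta)=\zeta(0)/(2d-1)$, all limit points of $|V_n|^{-1}\E M_{V_n}(\zeta_n)$ lie within $\eps$ of $\rho_c$. By proposition \ref{red}, stabilizability then implies $\rho(\sigma)\le\rho_c+\eps$, and explosion implies $\rho(\sigma)\ge\rho_c-\eps$.
\end{proof}

\section{Perturbing the stationary measure}

Our second criterion involves only finitely many toppling invariants. These invariants were introduced in finite volume in \cite{DRSV}. Their summable versions on $\Zd$ are due to \cite{SV}, and were first applied to stabilizability in \cite{HJL}.

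Let $G$ be the Green function, normalized by $\Delta G=\delta_0$. For $d=2$ it is a negative multiple of the potential kernel. The asymptotics of $G$, together with the difference estimates for harmonic functions \cite[Chapters 4 and 6]{LL}, show that
\begin{equation}\label{green}
\text{every difference of $G$ of order $j\ge1$ is }O(|x|^{2-d-j}).
\end{equation}

Let $\A$ be the group of finitely supported functions $\Zd\to\Z$. We call $p\in\A$ \emph{trivial} if $p\in\Delta\A$. With $\nabla$ the forward difference in the first coordinate, put
\[
g_p=\nabla^3p,\qquad w_p=G*g_p .
\]
Then $\Delta w_p=g_p$. By (\ref{green}), $w_p(x)=O(|x|^{-d-1})$, so $w_p$ is summable. For a stationary integrable configuration $\sigma$ with law $\nu$, define
\[
\widehat\sigma(p)=\widehat\nu(p)=\E\,\ex(\ip\sigma{w_p}).
\]

\begin{lemma}\label{alg}
\begin{itemize}
\item[a)] If $n\in\A$ and $\Delta n$ is supported in a box, then $n$ is supported in that box.
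\item[b)] Modulo $\Delta\A$, each element of $\A$ has exactly one representative supported on $\{x_d\in\{0,1\}\}$.
\item[c)] If $p$ is non-trivial, then $g_p$ is non-trivial and $w_p$ is not integer-valued.
\end{itemize}
\end{lemma}

\begin{proof}
If $x$ maximizes $\pm x_i$ over the support of $n$, then $\Delta n(x\pm e_i)=-n(x)\ne0$. This proves a). It also shows that a non-zero trivial function is not supported on two adjacent layers, which is the uniqueness in b).

For existence, note that a top layer $x_d=k\ge2$ can be removed by adding $\Delta n$ with $n$ supported on the layer $k-1$. This changes only the layers $k-2,k-1,k$. A bottom layer $k\le-1$ is removed in the same way.

The operator $\nabla$ is injective on $\A$, commutes with $\Delta$ and preserves layers. So b) shows that $g_p$ is non-trivial when $p$ is. An integer-valued $w_p$ would be finitely supported, and then $g_p=\Delta w_p$ would be trivial.
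\end{proof}

We now compare $w_p$ with finite volume invariants. Fix $p\in\A$ and $\gamma>0$. For large $n$ and $\dist(y,V_n^c)\ge\gamma n$, let $\theta_{n,y}=\Delta_{V_n}^{-1}\,g_p(\cdot-y)$, extended by zero outside $V_n$. Modulo one it belongs to $\Theta_{V_n}$, so $\ex(\ip\sigma{\theta_{n,y}})$ depends only on $[\sigma]_{V_n}$. The function $\theta_{n,y}-w_p(\cdot-y)$ is harmonic in $V_n$, with boundary values $O(n^{-d-1})$. The maximum principle and the decay of $w_p$ give
\begin{equation}\label{approx}
\sum_{x\in\Zd}|\theta_{n,y}(x)-w_p(x-y)|\le C_{p,\gamma}/n .
\end{equation}

\begin{proposition}\label{haar}
The measure $\mu$ is the only translation invariant measure $\nu$ on $\re$ such that $\widehat\nu(p)=0$ for all non-trivial $p$.
\end{proposition}

The entropy bound in the proof comes from a separated subgroup. This is in the spirit of \cite{Sol,SV}.

\begin{proof}
Let $p$ be non-trivial. By lemma \ref{alg}c and (\ref{approx}), $\theta_{n,0}$ is not integer-valued for large $n$. It then defines a non-constant character of $K_{V_n}$, whose mean under $\mu_{V_n}$ is zero. Letting $n\to\infty$ and using (\ref{approx}) gives $\widehat\mu(p)=0$.

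Conversely, let $\zeta$ have a law $\nu$ as in the statement. Put $w=w_{\delta_0}$ and $Y(y)=\ip\zeta{w(\cdot-y)}$ modulo one. Since $w_p=p*w$, we have $\E\,\ex(\ip pY)=\widehat\nu(p)$.

Let $\Lambda$ be a cube and $\theta\in\Theta_\Lambda$. If $p$ is trivial and supported in $\Lambda$, then $p=\Delta_\Lambda n$ by lemma \ref{alg}a, and so $\ip p\theta=0$. If $p$ is non-trivial, then $\widehat\nu(p)=0$. Therefore $Y|_\Lambda+\theta$ and $Y|_\Lambda$ have the same Fourier coefficients, and hence the same law.

Distinct elements of $\Theta_\Lambda$ are at distance at least $1/(4d)$ in the supremum norm. Indeed, if a real function $\theta$ has $|\theta|<1/(4d)$ and $\Delta_\Lambda\theta$ is integer-valued, then $\Delta_\Lambda\theta=0$, and so $\theta=0$.

Choose $R$ such that $2d\sum_{x\notin V_R}|w(x)|<1/(8d)$, and take $\Lambda=V_{n-R}$. Fixing $\zeta|_{V_n}$ confines $Y|_\Lambda$ to an open ball of radius $1/(8d)$. The translates of this ball by $\Theta_\Lambda$ are disjoint and equally likely. So every value of $\zeta|_{V_n}$ has probability at most $1/|\re_\Lambda|$. Since $|\re_{V_n}|\le(2d)^{|V_n\setminus\Lambda|}|\re_\Lambda|$, we obtain
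\begin{equation}\label{full}
H(\zeta|_{V_n})\ge\log|\re_{V_n}|-o(|V_n|).
\end{equation}
Corollary \ref{ent} with $\delta=0$ gives $\nu(f)=\mu(f)$ for all local $f$.
\end{proof}

\begin{proof}[Proof of theorem \ref{t5}]
Every measure on $\re$ satisfies $H(\zeta|_{V_n})\le\log|\re_{V_n}|$, and $\mu$ satisfies (\ref{full}). So $\mu$ has maximal entropy. Any translation invariant measure with the same entropy also satisfies (\ref{full}), and equals $\mu$ by corollary \ref{ent}.
\end{proof}

\begin{theorem}\label{crit2}
For every $\eps>0$ there are $s>0$ and a finite set $\mathcal P$ of non-trivial elements of $\A$ such that every field $\sigma$ with $\max_{p\in\mathcal P}|\widehat\sigma(p)|\le s$ satisfies $(D_\eps)$.
\end{theorem}

\begin{proof}
The translation invariant measures on $\re$ form a compact set, on which $\nu(\zeta(0))$ and each $\widehat\nu(p)$ are continuous. By proposition \ref{haar} and compactness, there are $\mathcal P$ and $s$ such that
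\begin{equation}\label{comp}
\max_{p\in\mathcal P}|\widehat\nu(p)|\le s\quad\Longrightarrow\quad|\nu(\zeta(0))-\rho_c|\le\eps .
\end{equation}

Given $\sigma$, take $\beta_n$ and $\zeta_n$ from proposition \ref{red} and extend them by zero. Let $\nu$ be a weak limit point of the laws of $\tau_y\zeta_n$, with $y$ uniform in $V_n$. It is translation invariant and concentrated on $\re$. Its density is at least $\rho(\sigma)$ if $\sigma$ is stabilizable, and at most $\rho(\sigma)$ if $\sigma$ explodes. By (\ref{comp}), it remains to show that $\widehat\nu=\widehat\sigma$.

Let $\dist(y,V_n^c)\ge\gamma n$. Then $\ip{\zeta_n}{\theta_{n,y}}=\ip{\sigma+\beta_n}{\theta_{n,y}}$ modulo one. The expectations of $|\zeta_n(x)|$, $|\sigma(x)|$ and $\beta_n(x)$ are bounded uniformly in $n$ and $x$. So (\ref{approx}) gives
\[
\big|\E\,\ex(\ip{\tau_y\zeta_n}{w_p})-\widehat\sigma(p)\big|\le O(1/n)+2\pi\sum_x\E\beta_n(x)\,|w_p(x-y)| .
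\]
The average over $y\in V_n$ of the last sum is at most $\|w_p\|_{\ell^1}|V_n|^{-1}\E M_{V_n}(\beta_n)$, which tends to zero. The excluded points $y$ form a fraction $O(\gamma)$ of $V_n$. Let $n\to\infty$ and then $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{t1}]
By independence and proposition \ref{haar}, the field $\sigma=\eta+\alpha$ has $\widehat\sigma(p)=\widehat\mu(p)\widehat\alpha(p)=0$ for all non-trivial $p$. By theorem \ref{crit2} it satisfies $(D_\eps)$ for every $\eps>0$. Its density is $\rho_c+\rho(\alpha)$.
\end{proof}

\section{Product measures}

\begin{proof}[Proof of theorem \ref{t2}]
Put $X=\omega(0)-\omega(e_1)$. Since $1-\cos2\pi t\ge8\|t\|^2$,
\[
|\E\,\ex(t\omega(0))|^2=\E\cos(2\pi tX)\le\exp\big(-8\,\E\|tX\|^2\big).
\]
Take the product over $t=w_p(x)$, $x\in\Zd$. For non-trivial $p$, proposition \ref{app} of the appendix gives
\begin{equation}\label{decay}
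|\widehat\omega(p)|^2\le\exp\Big(-8\,\E\sum_x\|Xw_p(x)\|^2\Big)\le\exp\big(8C_p-8c_p\,\E|X|^{a_p}\big).
\end{equation}
Let $\mathcal P$ and $s$ be as in theorem \ref{crit2}, and put $a=\min_{p\in\mathcal P}a_p$. As $X$ is an integer, $|X|^{a_p}\ge|X|^a$. So for $M$ large enough, $\E|X|^a\ge M$ implies
\[
|\widehat{\omega+\alpha}(p)|\le|\widehat\omega(p)|\le s\qquad(p\in\mathcal P).
\]
Finally, if all atoms of $\omega(0)$ are at most $q$, then $\pee(|X|\le k)\le(2k+1)q$ for every $k$. Hence $\E|X|^a\ge M$ when $q$ is small enough.
\end{proof}

For Poisson heights we estimate the entropy deficit. The device of counting characters through their integer Laplacians is taken from the work on mixing times in \cite{JLP,HJL}.

\begin{proof}[Proof of theorem \ref{t3}]
Let $\sigma=\omega_\lambda+\alpha$ and let $V$ be a cube. Represent each $\theta\in\Theta_V$ by a function with values in $(-1/2,1/2]$. The map $\theta\mapsto v=\Delta_V\theta\in\Z^V$ is injective, and $\sum_xv(x)^2\le16d^2\sum_x\theta(x)^2$. Therefore
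\[
|\E\,\ex(\ip\sigma\theta)|^2\le\exp\Big(-2\lambda\sum_x(1-\cos2\pi\theta(x))\Big)\le\exp\Big(-\frac\lambda{d^2}\sum_xv(x)^2\Big).
\]
By Parseval's identity,
\[
|K_V|\sum_{z\in K_V}\pee([\sigma]_V=z)^2=\sum_{\theta\in\Theta_V}|\E\,\ex(\ip\sigma\theta)|^2\le\Big(\sum_{k\in\Z}e^{-\lambda k^2/d^2}\Big)^{|V|}.
\]
Jensen's inequality gives $H([\sigma]_V)\ge-\log\sum_z\pee([\sigma]_V=z)^2$. So for $\lambda\ge1$,
\[
\delta(\sigma)\le\log\sum_{k\in\Z}e^{-\lambda k^2/d^2}\le C'e^{-\lambda/d^2},
\]
and theorem \ref{crit1} gives the first statement.

For the second, take $\alpha\equiv h$ and $\lambda_\pm=\rho_c-h\pm2Ce^{-c|h|}$. For very negative $h$ we have $\lambda_\pm\ge|h|$. So $h+\omega_{\lambda_-}$ is stabilizable and $h+\omega_{\lambda_+}$ explodes. Stabilizability is monotone in $\lambda$, and the claim follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{t4}]
Write $\xi^k=S\omega^k$, and let $q_k$ be the largest atom of $\omega^k(0)$. By lemma \ref{cons}, the non-negative variables $2d-1-\xi^k(0)$ have means bounded by a constant $J$. So the laws of $\xi^k$ are tight. Let $\nu$ be a limit point. It is translation invariant, and we check the other two hypotheses of proposition \ref{haar}.

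First we show that $\nu(\re)=1$. Let $N\le\infty$ be the number of grains that the origin receives when $\omega^k$ is toppled in $V\setminus\{0\}$, in the limit $V\uparrow\Zd$. It is independent of $\omega^k(0)$. On the event $m(0)=0$ we have $\xi^k(0)=\omega^k(0)+N$. Distinguish whether or not $\xi^k(0)$ is one of the $j$ values $2d-j,\ldots,2d-1$. Markov's inequality then gives
\[
\pee(m(0)=0)\le jq_k+J/j\qquad(j\ge1).
\]
So this probability tends to zero as $k\to\infty$. By lemma \ref{rec}b, the restriction of $\xi^k$ to a given finite set is recurrent with probability tending to one.

Next, $\ip{S_{V_n}\omega^k}{\theta_{n,0}}=\ip{\omega^k}{\theta_{n,0}}$ modulo one. Let $n\to\infty$, and use (\ref{dom}), (\ref{approx}) and lemma \ref{cons}. This gives $\widehat{\xi^k}(p)=\widehat{\omega^k}(p)$. For non-trivial $p$ this tends to zero by (\ref{decay}), because $q_k\to0$. Since $\E|\xi^k(0)|$ is bounded and $w_p$ is summable, the sum $\ip{\xi^k}{w_p}$ can be truncated with an $L^1$ error that is small uniformly in $k$. Hence $\widehat\nu(p)=0$, and so $\nu=\mu$.
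\end{proof}

\section{Appendix}

Here we prove the estimate used in (\ref{decay}). For a third difference of the planar Green function the exponent is $2/3$, as in \cite{HJL}. We need a version for all non-trivial invariants and all dimensions.

\begin{proposition}\label{app}
For every non-trivial $p\in\A$ there are $a_p\in(0,1)$ and $c_p,C_p>0$ such that
\[
\sum_{x\in\Zd}\|kw_p(x)\|^2\ge c_p|k|^{a_p}-C_p\qquad(k\in\Z).
\]
\end{proposition}

\begin{proof}
Write $g=g_p$. We first find a polynomial $Q$ with $\Delta Q=0$ and $\ip gQ\ne0$. By lemma \ref{alg}, $g$ is congruent modulo $\Delta\A$ to a non-zero function $\tilde g$ supported on the layers $x_d=0,1$. Choose polynomials $Q_0,Q_1$ on $\Z^{d-1}$ with
\[
\ip{\tilde g(\cdot,0)}{Q_0}+\ip{\tilde g(\cdot,1)}{Q_1}\ne0 .
\]
Define $Q_t$ for all $t\in\Z$ by $Q_{t+1}+Q_{t-1}=(2+\Delta')Q_t$, where $\Delta'$ is the toppling matrix of $\Z^{d-1}$. The map $U:(Q_t,Q_{t-1})\mapsto(Q_{t+1},Q_t)$ satisfies $(U-I)^2=\Delta'U$, and $\Delta'$ is nilpotent on polynomials of bounded degree. So $U$ is unipotent there, and $U^t$ is polynomial in $t$. Thus $Q(x',t)=Q_t(x')$ is a polynomial with $\Delta Q=0$ and $\ip gQ=\ip{\tilde g}Q\ne0$.

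From now on let $Q$ be such a polynomial of minimal degree $j$. Since $g=\nabla^3p$, we have $j\ge3$. Put $u=d-2+j$, so that $u>d$.

On the space of polynomials of degree less than $j$, the functional $\ip g\cdot$ vanishes on the kernel of $\Delta$. It therefore equals $\ip n{\Delta\,\cdot}$ for some finitely supported real function $n$. Then $g-\Delta n$ annihilates all polynomials of degree less than $j$, so it is a finite linear combination of translates of differences of $\delta_0$ of order $j$. Since $w_p=n+G*(g-\Delta n)$, estimate (\ref{green}) gives a constant $A$ with
\begin{equation}\label{upper}
|w_p(x)|\le A|x|^{-u}\qquad(x\ne0).
\end{equation}

For a matching lower bound, let $\chi$ be a smooth function on $\R^d$, equal to one for $|x|\le2$ and to zero for $|x|\ge3$. Put $Q_R(x)=\chi(x/R)Q(x)$. For large $R$,
\[
0\ne\ip gQ=\ip{\Delta w_p}{Q_R}=\ip{w_p}{\Delta Q_R}.
\]
The function $\Delta Q_R$ is $O(R^{j-2})$, and is supported in the annulus $E_R=\{R\le|x|\le4R\}$. By the Cauchy--Schwarz inequality,
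\[
\sum_{x\in E_R}w_p(x)^2\ge cR^{4-2j-d}=cR^{d-2u}.
\]
For large $|k|$ choose $R=(2A|k|)^{1/u}$. By (\ref{upper}), $|kw_p|\le1/2$ on $E_R$, and so
\[
\sum_x\|kw_p(x)\|^2\ge ck^2R^{d-2u}=c'|k|^{d/u}.
\]
This proves the claim with $a_p=d/u$. The finitely many remaining values of $k$ are absorbed in $C_p$.
\end{proof}

\end{document}
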